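\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{char}}

\newcommand{\OHD}{\mathcal{O}_{HD}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\betti}{\beta_1^{(2)}}

\title{Hyperbolicity of effective resistance, and the Cayley graphs admitting
non-constant harmonic functions of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free effective resistance of a network is a Gromov hyperbolic
metric whenever Kirchhoff's cycle law, for functions of finite energy, needs to
be checked only on short cycles. Every finitely generated group that satisfies
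the weak Atiyah conjecture has this property, whether or not it is finitely
presented.

For these groups we characterize geometrically the existence of non-constant
harmonic functions of finite energy, and show that it forces acylindrical
hyperbolicity. In particular, every finitely generated linear group in
characteristic zero with positive first $\ell^2$-Betti number is acylindrically
hyperbolic.
\end{abstract}

\section{Introduction}

A network belongs to $\OHD$ if all its harmonic functions of finite energy are
constant. Carmesin \cite{Ca} proved that a connected locally finite network lies
outside $\OHD$ exactly when it has two disjoint transient subnetworks that are
separated by a potential of finite energy. This leaves open what such a network
looks like. The question is of particular interest for Cayley graphs, since a
Cayley graph of an infinite group $\Gamma$ lies outside $\OHD$ if and only if
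the first $\ell^2$-Betti number $\betti(\Gamma)$ is positive
\cite[Section 10.8]{LP}. We show that the answer involves negative curvature,
provided that distances are measured by the free effective resistance $R$.

\medskip

Three examples with unit resistances indicate what to expect. In a tree, $R$ is
the graph distance, which is hyperbolic. In the square grid the graph distance is
far from hyperbolic. However, $R$ is a multiple of the logarithm of the Euclidean
distance up to a bounded error, so $R$ is hyperbolic by Ptolemy's inequality. In
a cycle of length $L$, the hyperbolicity constant of $R$ is of order $L$.

Long cycles turn out to be the only obstruction, and they matter only if
functions of finite energy can detect them. Call a network \emph{$L$-local} if
every antisymmetric function of finite energy that satisfies Kirchhoff's cycle
law on the cycles of total resistance at most $L$ satisfies it on all cycles.
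Call it \emph{local} if it is $L$-local for some $L$. Our main result is:

\begin{thm}\label{main}
In a connected locally finite $L$-local network, any vertices $a,b,c,d$ satisfy
\[
R(a,d)+R(b,c)\le \max\{R(a,b)+R(c,d),\ R(a,c)+R(b,d)\}+8L .
\]
That is, the metric $R$ is $4L$-hyperbolic.
\end{thm}

No symmetry and no bound on the degrees is assumed, and the linear dependence on
$L$ is best possible. For instance, the 1-skeleton of any locally finite simply
connected simplicial complex, with unit resistances, has a $12$-hyperbolic
resistance metric.

\medskip

Locality is much weaker than simple connectivity. We shall see that a Cayley graph
is local as soon as the group satisfies the weak Atiyah conjecture, which is
recalled in Section~\ref{sec:local}, however many relations the group needs. This
leads to the following characterization.

\begin{thm}\label{char}
Let $G$ be a Cayley graph of a finitely generated group $\Gamma$. Suppose that
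$\Gamma$ satisfies the weak Atiyah conjecture or, more generally, that $G$ is
local. Then $G$ is not in $\OHD$ if and only if $\Gamma$ is not virtually cyclic
and $R(1,\gamma^n)$ grows linearly in $n$ for some $\gamma\in\Gamma$. In this
case $\Gamma$ is acylindrically hyperbolic.
\end{thm}

The weak Atiyah conjecture is a theorem for large classes of groups, and for these
we obtain an unconditional statement.

\begin{cor}\label{classes}
A finitely generated group with positive first $\ell^2$-Betti number is
acylindrically hyperbolic if it is quasi-isometric to a finitely generated group
of one of the following kinds:
\begin{enumerate}
\item a linear group over a field of characteristic zero;
\item a subgroup of the mapping class group of a compact surface, or of
$\mathrm{Out}(F_n)$;
\item a locally indicable group.
\end{enumerate}
\end{cor}

There are two earlier results in this direction. Peterson and Thom \cite{PT}
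found free subgroups in torsion-free groups with $\betti>0$, assuming a
consequence of the strong Atiyah conjecture. Osin \cite{O1} proved that a
\emph{finitely presented} group with $\betti>0$ that maps onto $\mathbb Z$ is
acylindrically hyperbolic, and asked whether the map onto $\mathbb Z$ is needed.
Finitely presented groups have local Cayley graphs, so Theorem~\ref{char} covers
his question. Its main point, though, is that the finite presentation can be
dropped as well. One cannot do this by passing to a finitely presented cover,
because acylindrical hyperbolicity is not inherited by quotients. Nor can it be
done without some hypothesis: L\"uck and Osin \cite{LO} constructed finitely
generated torsion groups with $\betti>0$. Whether torsion-freeness alone suffices
is not settled here.

\medskip

The proof of Theorem~\ref{main} is a length--area argument with truncated
potentials. Level sets of harmonic functions were used in Gromov's proof of
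Stallings' theorem, see \cite{Ka}. Babson and Benjamini \cite{BB} and Tim\'ar
\cite{Ti} showed that minimal cuts are coarsely connected when short cycles
generate the cycle space. Our key step, Lemma~\ref{conn}, is that for
\emph{almost every} level cut of a current this remains true under the
finite-energy hypothesis alone. For planar graphs of bounded degree, logarithmic
estimates for $R$ were obtained from circle packings by Jonasson and Schramm
\cite{JS}.

Section~\ref{sec:def} fixes the notation, and Section~\ref{sec:main} contains the
proof of Theorem~\ref{main}. In Section~\ref{sec:cons} we deduce
Theorem~\ref{char} and Corollary~\ref{classes}. This uses a result on group
actions that is proved in Section~\ref{sec:action}.

\section{Definitions and basic facts}\label{sec:def}

Our notation mostly follows \cite{Ca}. A \emph{network} $(G,r)$ consists of a
graph $G$, possibly with parallel edges, and \emph{resistances}
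$r\colon E(G)\to\mathbb R_{>0}$. Throughout, $G$ is connected and locally finite.
Cayley graphs are taken with respect to finite generating sets and carry unit
resistances. A set of vertices is \emph{connected} if it induces a connected
subgraph.

\subsection{Energy and Kirchhoff's cycle law (K2)}

The \emph{energy} of an antisymmetric function $\varphi$ on the directed edges is
$\En(\varphi)=\sum_{e\in E(G)} r(e)\varphi(\vec e)^2$. Those of finite energy
form a Hilbert space $\mathcal H$ with $\|\varphi\|^2=\En(\varphi)$. We say that
$\varphi$ \emph{satisfies (K2) on a cycle} $C$ if
\begin{equation}\tag{K2}
\sum_{\vec e\in\vec C} r(e)\varphi(\vec e)=0 ,
\end{equation}
where $\vec C$ is an orientation of $C$. Once $L$ is fixed, a cycle $C$ is
\emph{short} if $\sum_{e\in C}r(e)\le L$.

A \emph{potential} is a function $\rho\colon V(G)\to\mathbb R$. It induces the
antisymmetric function $\rho_E(\vec e)=(\rho(x)-\rho(y))/r(e)$, where $\vec e$
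points from $x$ to $y$. We write $\En(\rho)=\En(\rho_E)$ and
$|d\rho|(e)=|\rho(x)-\rho(y)|$, so that $\En(\rho)=\sum_e |d\rho|(e)^2/r(e)$.
The elements of $\mathcal H$ that are induced by potentials are exactly those
satisfying (K2) on all cycles. They form a closed subspace $\mathcal D$.

\subsection{The free current}

For vertices $a,b$, the functional $\rho_E\mapsto\rho(a)-\rho(b)$ is bounded on
$\mathcal D$. Hence there is a unique $i_{ab}\in\mathcal D$ with
\begin{equation}\label{repr}
\langle i_{ab},\rho_E\rangle=\rho(a)-\rho(b)
\quad\text{for all potentials $\rho$ of finite energy.}
\end{equation}
This is the \emph{free current} of intensity $1$ from $a$ to $b$. Let $u_{ab}$ be
a potential inducing it. The \emph{free effective resistance} is
$R(a,b)=\|i_{ab}\|^2$, and it is a metric on $V(G)$; see \cite[Chapter 9]{LP}.
Since $i_{ab}+i_{bc}=i_{ac}$, polarization gives
\begin{equation}\label{polar}
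u_{ab}(c)-u_{ab}(d)=\langle i_{ab},i_{cd}\rangle
=\tfrac12\bigl(R(a,d)+R(b,c)-R(a,c)-R(b,d)\bigr).
\end{equation}

The \emph{truncation} of a potential $u$ to $[\alpha,\beta]$ is the potential
$\min\{\beta,\max\{\alpha,u\}\}$. The following facts are standard.

\begin{lem}\label{levels}
Let $u=u_{ab}$.
\begin{enumerate}
\item For every real $s$, the set $\{u>s\}$ is either empty or connected and
contains $a$. Likewise $\{u<s\}$ is either empty or connected and contains $b$.
In particular, $u(b)\le u\le u(a)$.
\item The truncation of $u$ to $[\alpha,\beta]$ has energy at most
$\beta-\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that along each edge the increment of a potential $\rho$ lies between $0$
and the increment of $u$. Then $\rho$ has finite energy, and by \eqref{repr}
\[
\En(\rho)\le\langle i_{ab},\rho_E\rangle=\rho(a)-\rho(b).
\]
Applied to the truncation, this proves the second assertion. If $K$ is a component
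of $\{u>s\}$ that avoids $a$, we apply it to $\rho=(u-s)1_K$ and get
$\En(\rho)\le0$. This is impossible because $\rho$ is not constant. The case of
$\{u<s\}$ is symmetric.
\end{proof}

\subsection{Hyperbolicity}

The \emph{Gromov product} of $x$ and $y$ at $o$ is
\begin{equation}\label{gp}
(x|y)_o=\tfrac12\bigl(R(o,x)+R(o,y)-R(x,y)\bigr)=\langle i_{xo},i_{yo}\rangle .
\end{equation}
The metric $R$ is \emph{$\delta$-hyperbolic} if
$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$ for all $o,x,y,z$. This is equivalent
to the inequality of Theorem~\ref{main} with $2\delta$ in place of $8L$. We do not
require the space to be geodesic.

An isometry $\gamma$ of a metric space $(X,d)$ is \emph{loxodromic} if
$d(o,\gamma^no)\ge cn$ for some $c>0$, some point $o$ and all $n\ge 1$. If a group
$\Gamma$ acts on $X$ by isometries, then $\gamma\in\Gamma$ is \emph{WPD} if for all
$x\in X$ and $\varepsilon>0$ there is an $N$ such that only finitely many
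$\sigma\in\Gamma$ move both $x$ and $\gamma^Nx$ by at most $\varepsilon$. By
\cite[Theorem 1.2]{O2}, a group is \emph{acylindrically hyperbolic} if and only if
it is not virtually cyclic and has an action on a geodesic hyperbolic space with a
loxodromic WPD element. Such groups contain non-abelian free subgroups and are not
simple; indeed they are SQ-universal \cite{DGO}.

\section{Proof of the main result}\label{sec:main}

In this section $(G,r)$ is $L$-local. In the next two lemmas, $u=u_{ab}$ and
$u(b)\le\alpha<\beta\le u(a)$. Let $J$ be the interval $(\alpha,\beta)$ with the
countably many values of $u$ removed. For $s\in J$, the \emph{level cut} $B_s$ is
the set of edges between $\{u>s\}$ and $\{u<s\}$. We write $|A|$ for the Lebesgue
measure of $A\subseteq\mathbb R$.

Two edges of $B_s$ are \emph{$s$-equivalent} if they are joined by a finite
sequence of edges of $B_s$ in which any two consecutive edges lie on a common short
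cycle.

\begin{lem}\label{conn}
For almost every $s\in J$, all edges of $B_s$ are $s$-equivalent.
\end{lem}

The idea is that if many level cuts fell into pieces, then the current through one
of the pieces would satisfy (K2) on the short cycles but violate it on a long one.

\begin{proof}
Suppose that $e,f\in B_s$ are not $s$-equivalent. Both sides of $B_s$ are
connected by Lemma~\ref{levels}, so some cycle $Z$ meets $B_s$ exactly in $e$ and
$f$.

For each triple $(e,f,Z)$, consider the set of those $s\in J$ for which
$E(Z)\cap B_s=\{e,f\}$ and $e,f$ are not $s$-equivalent. It is a Borel set, as it
is determined by countably many conditions of the form $g\in B_s$. There are only
countably many triples. So if the lemma fails, then for one triple this set $A$
has positive measure.

For $s\in A$, let $K_s$ be the $s$-equivalence class of $e$. Put
$\chi_s(\vec g)=1$ if $g\in K_s$ and $\vec g$ points from $\{u>s\}$ to $\{u<s\}$.
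Put $\chi_s(\vec g)=-1$ for the reverse direction, and $\chi_s(\vec g)=0$ if
$g\notin K_s$. Define
\[
\varphi(\vec g)=\frac1{r(g)}\int_A\chi_s(\vec g)\,ds .
\]
An edge $g$ lies in $B_s$ only if $s$ is between the values of $u$ at its ends.
Hence $|\varphi|\le|u_E|$, and $\varphi$ has finite energy.

Let $C$ be a short cycle and $s\in A$. If $C$ contains an edge of $K_s$, then all
edges of $C$ in $B_s$ belong to $K_s$. As $\vec C$ crosses $B_s$ equally often in
the two directions, $\chi_s$ sums to zero along $\vec C$. The same is true if $C$
avoids $K_s$. Integrating over $A$ shows that $\varphi$ satisfies (K2) on every
short cycle.

On the other hand, orient $Z$ so that $u$ decreases along $e$. For every $s\in A$,
the only edge of $Z$ in $K_s$ is $e$. Therefore
\[
\sum_{\vec g\in\vec Z}r(g)\varphi(\vec g)=|A|>0 ,
\]
which contradicts $L$-locality.
\end{proof}

We use this connectivity to bound how much a second potential can vary along the
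level cuts.

\begin{lem}\label{osc}
Let $U$ be the truncation of $u$ to $[\alpha,\beta]$, let $W$ be a potential of
finite energy, and let $\kappa>0$. Suppose that for every $s\in J$ there are
distinct edges $e,f\in B_s$ and end-vertices $x$ of $e$ and $y$ of $f$ with
$W(x)-W(y)\ge\kappa$. Then
\[
\kappa\,(\beta-\alpha)\le 4L\sqrt{\En(U)\,\En(W)} .
\]
\end{lem}

\begin{proof}
Call a finite sequence $C_1,\dots,C_k$ of short cycles \emph{good for $s$} if
\begin{itemize}
\item each $C_j$ contains an edge of $B_s$;
\item no edge lies in more than two of the $C_j$;
\item the union of the $C_j$ is connected and contains two vertices whose
$W$-values differ by at least $\kappa$.
\end{itemize}
Almost every $s\in J$ has a good sequence. Indeed, Lemma~\ref{conn} provides a
sequence of short cycles, each meeting $B_s$, such that the first contains $x$,
the last contains $y$, and consecutive ones share a vertex. In a shortest such
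sequence, non-consecutive cycles are disjoint, so the sequence is good.

Enumerate all finite sequences of short cycles. Let $H_s$ be the edge set of the
union of the first sequence that is good for $s$. Let $J_n$ be the Borel set of
those $s\in J$ for which this sequence is among the first $n$. Then
$|J_n|\to\beta-\alpha$. Fix $n$ and put
\[
w(e)=\bigl|\{s\in J_n: e\in H_s\}\bigr|,\qquad
M=\Bigl(\sum_e r(e)w(e)^2\Bigr)^{1/2}.
\]
The function $w$ has finite support, so $M<\infty$. For any potential $\rho$ of
finite energy, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int_{J_n}\sum_{e\in H_s}|d\rho|(e)\,ds=\sum_e w(e)\,|d\rho|(e)
\le M\sqrt{\En(\rho)} .
\end{equation}
Taking $\rho=W$ and using the third property of good sequences, we get
$\kappa|J_n|\le M\sqrt{\En(W)}$. It remains to show that $M\le4L\sqrt{\En(U)}$.

For each edge $e$, fix an end-vertex and let $m(e)$ be the value of $U$ there.
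Let $C$ be a short cycle that meets $B_s$. Then $s$ lies between the minimum and
the maximum of $U$ on $C$, and so does $m(e)$ for every $e\in C$. This maximum and
minimum differ by at most $\frac12\sum_{g\in C}|dU|(g)$. Hence
\[
\sum_{e\in C}r(e)\,|s-m(e)|\le\frac L2\sum_{g\in C}|dU|(g).
\]
Summing over the cycles of a good sequence, each edge being counted at most twice,
we obtain
\begin{equation}\label{slab}
\sum_{e\in H_s}r(e)\,|s-m(e)|\le L\sum_{g\in H_s}|dU|(g).
\end{equation}

Now integrate \eqref{slab} over $J_n$. For any real $m$ and any measurable
$A\subseteq\mathbb R$ we have $\int_A|s-m|\,ds\ge|A|^2/4$. So the integral of the
left side is at least $\sum_e r(e)w(e)^2/4=M^2/4$. By \eqref{cs}, the integral of
the right side is at most $LM\sqrt{\En(U)}$. Thus $M\le4L\sqrt{\En(U)}$, and
letting $n\to\infty$ finishes the proof.
\end{proof}

We apply Lemma~\ref{osc} to two currents whose level cuts cross each other.

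\begin{thmA}
In a connected locally finite $L$-local network, any vertices $a,b,c,d$ satisfy
\[
R(a,d)+R(b,c)\le \max\{R(a,b)+R(c,d),\ R(a,c)+R(b,d)\}+8L .
\]
\end{thmA}

\begin{proof}
Let $u=u_{ab}$ and $v=u_{ac}$. By \eqref{polar},
\begin{align*}
\Delta&:=u(c)-u(d)=\tfrac12\bigl(R(a,d)+R(b,c)-R(a,c)-R(b,d)\bigr),\\
\Delta'&:=v(b)-v(d)=\tfrac12\bigl(R(a,d)+R(b,c)-R(a,b)-R(c,d)\bigr).
\end{align*}
The assertion is that $\min\{\Delta,\Delta'\}\le4L$. We may assume that both
numbers are positive, and we prove the stronger bound $\Delta\Delta'\le16L^2$.

Put $\alpha=u(d)$ and $\beta=u(c)$, and let $U$ be the truncation of $u$ to
$[\alpha,\beta]$. Choose $t,t'$ with $v(d)<t<t'<v(b)$, let $W$ be the truncation
of $v$ to $[t,t']$, and put $\kappa=t'-t$. By Lemma~\ref{levels},
$\En(U)\le\Delta$ and $\En(W)\le\kappa$.

The same lemma gives an $a$--$b$ path $P$ in $\{v>t'\}$ and a $c$--$d$ path $Q$ in
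$\{v<t\}$. These paths are disjoint, with $W=t'$ on $P$ and $W=t$ on $Q$. For
$s\in J$ we have
\[
u(a)\ge u(c)>s>u(d)\ge u(b),
\]
so each of $P$ and $Q$ contains an edge of $B_s$. Thus Lemma~\ref{osc} applies and
yields $\kappa\Delta\le4L\sqrt{\Delta\kappa}$, that is, $\kappa\Delta\le16L^2$.
As $\kappa$ can be taken arbitrarily close to $\Delta'$, the theorem follows.
\end{proof}

To see that the dependence on $L$ is optimal, take a cycle with four edges of
resistance $L/4$. Adjacent vertices have effective resistance $3L/16$ and opposite
vertices have $L/4$. So $8L$ cannot be replaced by anything smaller than $L/8$.

\section{Consequences of Theorem \ref{main}}\label{sec:cons}

\subsection{Local networks}\label{sec:local}

A network is $L$-local if every oriented cycle is a real linear combination of
oriented short cycles. This covers the 1-skeletons of simply connected simplicial
complexes, with $L=3$, and the Cayley graphs of finitely presented groups. We now
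turn to examples in which the short cycles need not generate.

A group $\Gamma$ satisfies the \emph{weak Atiyah conjecture} if there is an integer
$l\ge1$ with the following property: for every matrix over $\mathbb Z\Gamma$, the
kernel of the induced operator $\ell^2(\Gamma)^m\to\ell^2(\Gamma)^k$ has von
Neumann dimension in $\frac1l\mathbb Z$. This property passes to subgroups and to
overgroups of finite index. We refer to \cite{Lu} for these facts and for von
Neumann dimension. The next proof uses a familiar device, the stabilization of
dimensions; compare \cite{JL}.

\begin{prop}\label{atiyah}
The Cayley graphs of a finitely generated group that satisfies the weak Atiyah
conjecture are local.
\end{prop}

\begin{proof}
Let $S$ be the generating set. The Cayley graph has one edge from $x$ to $xs$ for
each $x\in\Gamma$ and $s\in S$, so $\mathcal H\cong\ell^2(\Gamma)^S$. Let
$\mathcal D_n\subseteq\mathcal H$ consist of the functions that satisfy (K2) on
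all cycles of length at most $n$.

These cycles fall into finitely many $\Gamma$-orbits. Choose oriented
representatives $\vec C_1,\dots,\vec C_k$. Then $\mathcal D_n$ is the kernel of
the operator $\mathcal H\to\ell^2(\Gamma)^k$ that records the sums along the
cycles $x\vec C_j$, and this operator is given by a matrix over $\mathbb Z\Gamma$.

Hence the dimensions of $\mathcal D_1\supseteq\mathcal D_2\supseteq\cdots$ lie in
the finite set $\frac1l\mathbb Z\cap[0,|S|]$, and are constant from some index $L$
on. Nested closed invariant subspaces of the same finite von Neumann dimension are
equal. Therefore $\mathcal D_L=\bigcap_n\mathcal D_n=\mathcal D$, which says that
the Cayley graph is $L$-local.
\end{proof}

\begin{prop}\label{qi}
A Cayley graph $G'$ that is quasi-isometric to a local Cayley graph $G$ is local.
\end{prop}

\begin{proof}
Let $G$ be $L$-local, and let $f\colon G\to G'$ and $g\colon G'\to G$ be
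quasi-inverse quasi-isometries. Extend them to walks by sending each edge to a
walk of bounded length between the images of its ends, compatibly with reversal.

Let $L'$ be large, and let $\varphi'$ be a function of finite energy on $G'$ that
satisfies (K2) on all cycles of length at most $L'$. It then sums to zero along
all closed walks of length at most $L'$. Define $\varphi(\vec e)$ to be the sum of
$\varphi'$ along $f(\vec e)$. These walks have bounded length and use each edge
boundedly often, so $\varphi$ has finite energy. If $L'$ is large enough,
$\varphi$ satisfies (K2) on the cycles of length at most $L$, and hence on all
cycles. Thus $\varphi'$ sums to zero along $f(g(Z))$ for every closed walk $Z$ in
$G'$.

Join each vertex $x$ of $G'$ to $f(g(x))$ by a path of bounded length. An edge of
$G'$, its image under $f\circ g$, and the paths at its two ends form a closed walk
of bounded length. So if $L'$ is large enough, $\varphi'$ has the same sum along
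$Z$ as along $f(g(Z))$, namely zero. The required size of $L'$ does not depend on
$\varphi'$.
\end{proof}

\subsection{Cayley graphs not in $\OHD$}

The following theorem, which is proved in Section~\ref{sec:action}, turns the
hyperbolicity of $R$ into information about groups.

\begin{thm}\label{action}
Let a group $\Gamma$ act on a network by resistance-preserving automorphisms, with
finite vertex stabilizers. Suppose that $R$ is $\delta$-hyperbolic.
\begin{enumerate}
\item If $\Gamma$ is non-amenable and its orbits are unbounded with respect to $R$,
then $\Gamma$ contains a loxodromic element.
\item If $\Gamma$ contains a loxodromic element and is not virtually cyclic, then
$\Gamma$ is acylindrically hyperbolic.
\end{enumerate}
\end{thm}

We also need a well-known fact, whose short proof we include.

\begin{lem}\label{unbounded}
If a Cayley graph $G$ is not in $\OHD$, then $R$ is unbounded.
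\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the closed subspace of
functions induced by harmonic potentials. It commutes with the group action. Put
$b(x)=\Pi i_{x1}$, where $1$ is the identity element.

By \eqref{repr}, $\langle b(x),h_E\rangle=h(x)-h(1)$ for every harmonic $h$ of
finite energy. So $b$ is a harmonic map into $\mathcal H$, and it is non-constant
since $G\notin\OHD$. Moreover $\|b(xs)-b(x)\|=\|b(s)\|$ for all $x$ and $s$.

Hence if $(X_n)$ is simple random walk started at $1$, then $(b(X_n))$ is a
martingale whose increments all have the same mean square $\tau>0$. Therefore
$\mathbb E\,R(1,X_n)\ge\mathbb E\,\|b(X_n)\|^2=n\tau$.
\end{proof}

\begin{thmB}
Let $G$ be a Cayley graph of a finitely generated group $\Gamma$. Suppose that
$\Gamma$ satisfies the weak Atiyah conjecture or, more generally, that $G$ is
local. Then $G$ is not in $\OHD$ if and only if $\Gamma$ is not virtually cyclic
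and $R(1,\gamma^n)$ grows linearly in $n$ for some $\gamma\in\Gamma$. In this
case $\Gamma$ is acylindrically hyperbolic.
\end{thmB}

\begin{proof}[Proof of the forward implication]
By Proposition~\ref{atiyah} and Theorem~\ref{main}, the metric $R$ is hyperbolic.
Cayley graphs of amenable groups are in $\OHD$, see \cite{CG} and
\cite[Chapter 10]{LP}. So $\Gamma$ is non-amenable, and in particular not
virtually cyclic. By Lemma~\ref{unbounded}, $R$ is unbounded.
Theorem~\ref{action} now provides a loxodromic element $\gamma$, and shows that
$\Gamma$ is acylindrically hyperbolic.
\end{proof}

\begin{proof}[Proof of the backward implication]
Again $R$ is hyperbolic, so $\Gamma$ is acylindrically hyperbolic by
Theorem~\ref{action}. Thus $\Gamma$ is non-amenable and $G$ is transient. Let
$\theta$ be a unit flow of finite energy from $1$ to infinity.

For any vertices $x$ and $y$, the difference $x\theta-y\theta$ is a unit
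$x$--$y$ flow of energy at most $4\En(\theta)$. So the wired effective resistance,
which is the least energy of such a flow, is bounded. Since $R$ is unbounded, the
free and wired currents differ for some pair of vertices. By Doyle's theorem
\cite[Section 2.4]{Ca}, $G$ is not in $\OHD$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classes}]
By Propositions~\ref{atiyah} and~\ref{qi} and Theorem~\ref{char}, it suffices to
know that the listed groups satisfy the weak Atiyah conjecture.

A finitely generated linear group in characteristic zero embeds in some
$\mathrm{GL}_d(\mathbb Z_p)$ by Cassels' theorem \cite{Cas}. So it has a subgroup
of finite index inside a torsion-free congruence subgroup, and for these the
dimensions in question are integers by a theorem of Farkas and Linnell \cite{FL}.
For mapping class groups and $\mathrm{Out}(F_n)$, the weak Atiyah conjecture was
proved by Fisher and Ng \cite{FN}, and it passes to their subgroups. For locally
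indicable groups it holds with $l=1$, by Jaikin-Zapirain and L\'opez-\'Alvarez
\cite{JLA}.
\end{proof}

Each new case of the Atiyah conjecture extends Corollary~\ref{classes}. An example
is the recent preprint \cite{Hyp} on torsion-free subgroups of hyperbolic groups.

\subsection{Simple groups and torsion groups}

Osin and Thom \cite{OT} conjectured a bound on $\betti$ for torsion-free groups
that would make it vanish for torsion-free simple groups. As acylindrically
hyperbolic groups are not simple, Theorem~\ref{char} reduces the finitely
generated case of this prediction to the Atiyah conjecture.

\begin{cor}
A finitely generated simple group that satisfies the weak Atiyah conjecture has
vanishing first $\ell^2$-Betti number.\qed
\end{cor}

The torsion groups of L\"uck and Osin \cite{LO} show the limits of the method.
Their Cayley graphs are not in $\OHD$, and they have no loxodromic elements. By
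Lemma~\ref{unbounded} and Theorem~\ref{action}, their resistance metrics are not
hyperbolic. So locality cannot be omitted from Theorem~\ref{main} even for Cayley
graphs, nor from Theorem~\ref{char}.

\section{Proof of Theorem \ref{action}}\label{sec:action}

The group $\Gamma$ acts on $\mathcal H$ by an orthogonal representation $\pi$,
with $\pi(\sigma)i_{xy}=i_{\sigma x,\sigma y}$. Since stabilizers are finite,
$\pi$ is contained in a multiple of the regular representation $\lambda$.
Approximating by functions of finite support also shows the following.
\begin{equation}\label{mixing}
\begin{minipage}[c]{0.8\textwidth}
For $\varphi\in\mathcal H$ and $\eta>0$, only finitely many $\sigma\in\Gamma$
satisfy $\langle\pi(\sigma)\varphi,\varphi\rangle\ge\eta$.
\end{minipage}
\end{equation}

Fix a vertex $o$. We start with Gromov's criterion for loxodromic isometries
\cite{Gr}, whose proof does not need geodesics.

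\begin{lem}\label{lox}
If $R(o,\gamma o)>2(\gamma o|\gamma^{-1}o)_o+2\delta$, then $\gamma$ is
loxodromic.
\end{lem}

\begin{proof}
Put $x_n=\gamma^no$, $D=R(o,\gamma o)$ and $p=(\gamma o|\gamma^{-1}o)_o$. We show
by induction that $(x_0|x_{n+1})_{x_n}\le p+\delta$ for all $n\ge1$. For $n=1$ the
left side equals $p$. If the claim holds for $n$, then
\[
(x_0|x_n)_{x_{n+1}}=D-(x_0|x_{n+1})_{x_n}\ge D-p-\delta>p+\delta .
\]
Hyperbolicity gives
\[
p=(x_n|x_{n+2})_{x_{n+1}}\ge
\min\{(x_0|x_n)_{x_{n+1}},\ (x_0|x_{n+2})_{x_{n+1}}\}-\delta ,
\]
so the claim holds for $n+1$. It follows that
$R(x_0,x_{n+1})\ge R(x_0,x_n)+D-2p-2\delta$ for all $n\ge1$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{action}]
Suppose that the orbits are unbounded and that no element is loxodromic. We show
that $\Gamma$ is amenable.

Let $F\subseteq\Gamma$ be finite and non-empty, and put
$K=\max_{\sigma\in F}R(o,\sigma o)$. Take $\gamma\in\Gamma$ with
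$D=R(o,\gamma o)$ large, and let $\sigma\in F$. Then
$R(o,\sigma\gamma o)\ge D-K$. Applying Lemma~\ref{lox} to $\gamma$ and to
$\sigma\gamma$ gives
\[
(\gamma o|\gamma^{-1}o)_o\ge\frac D2-\delta,\qquad
(\sigma\gamma o|\gamma^{-1}\sigma^{-1}o)_o\ge\frac{D-K}2-\delta .
\]
The points $\gamma^{-1}\sigma^{-1}o$ and $\gamma^{-1}o$ have distance at most $K$,
so replacing the former by the latter changes the second product by at most $K$.
Hyperbolicity then yields
\[
(\sigma\gamma o|\gamma o)_o\ge \frac D2-\frac{3K}2-2\delta .
\]

Let $\varphi=i_{\gamma o,o}$, so that $\|\varphi\|^2=D$. We have
$\pi(\sigma)\varphi=i_{\sigma\gamma o,o}-i_{\sigma o,o}$, and
$(\sigma o|\gamma o)_o\le K$. Hence \eqref{gp} gives
\[
\langle\pi(\sigma)\varphi,\varphi\rangle
=(\sigma\gamma o|\gamma o)_o-(\sigma o|\gamma o)_o
\ge\frac D2-\frac{5K}2-2\delta .
\]
If $D$ is large enough, this is at least $\|\varphi\|^2/3$ for all $\sigma\in F$.

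Consequently $\|\lambda(\mu)\|\ge\|\pi(\mu)\|\ge1/3$ for every finitely supported
probability measure $\mu$ on $\Gamma$. Applying this to the convolution powers of
$\mu$, we get $\|\lambda(\mu)\|^n\ge1/3$ for all $n$. So $\|\lambda(\mu)\|=1$ for
every such $\mu$, and $\Gamma$ is amenable by Kesten's criterion \cite{Ke}.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{action}]
Let $(X,d)$ be the injective hull of the metric space $(V(G),R)$. It is a geodesic
space that contains $(V(G),R)$ isometrically, and the action of $\Gamma$ extends
canonically to an isometric action on it. It is hyperbolic by
\cite[Proposition 1.3]{La}. It suffices to show that every loxodromic element
$\gamma$ is WPD for the action on $X$.

Given $x\in X$ and $\varepsilon>0$, put $\varepsilon'=\varepsilon+2d(x,o)$. Choose
$N$ so that $y=\gamma^No$ satisfies $R(o,y)\ge2\varepsilon'+1$, and let
$\varphi=i_{oy}$. If $\sigma$ moves $x$ and $\gamma^Nx$ by at most $\varepsilon$,
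then it moves $o$ and $y$ by at most $\varepsilon'$. Thus
\[
\|\pi(\sigma)\varphi-\varphi\|=\|i_{\sigma o,o}-i_{\sigma y,y}\|
\le2\sqrt{\varepsilon'} ,
\]
and therefore
\[
\langle\pi(\sigma)\varphi,\varphi\rangle
=\|\varphi\|^2-\tfrac12\|\pi(\sigma)\varphi-\varphi\|^2
\ge R(o,y)-2\varepsilon'\ge1 .
\]
By \eqref{mixing}, there are only finitely many such $\sigma$.
\end{proof}

\end{document}
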